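\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Pr{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\T{\mathsf{T}}
\def\OK{\mathcal{O}_K}
\def\a{\alpha}
\def\la{\lambda}
\def\La{\Lambda}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\ord{\operatorname{ord}}
\def\dlog{\operatorname{dlog}}

\title{Vojta's Conjecture and Lattice Points on Circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming Vojta's conjecture, we prove that the lattice points on a circle form a $\Lambda(p)$--set for every finite $p$, with a constant independent of the circle. Thus Bourgain's conjecture on $L^p$ norms of toral eigenfunctions holds in dimension two. The same hypothesis yields the Cilleruelo--Granville conjecture on short arcs and Ruzsa's conjecture on close divisors.
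\end{abstract}

\section{Introduction}

In this paper we apply a conjecture from Diophantine geometry to the additive structure of lattice points on circles. The general idea of using such a conjecture comes from the work of Shkredov and Solymosi \cite{ShS}, which continues that of Cilleruelo and Granville \cite{CG}. There a sum with many representations produces many rational points on a member of a fixed family of curves. The Uniformity Conjecture of Caporaso, Harris and Mazur \cite{CHM} forbids this, and bounds for additive energies of squares follow.

The corresponding family for circles is not of general type. For instance, the representations of a vector as a sum of three unit vectors form a curve of genus one. We assume a quantitative form of the Bombieri--Lang conjecture, Vojta's height inequality (Conjecture \ref{conj:V} below). {\it The three theorems of this introduction are conditional on it.} A proof of Vojta's conjecture was announced by Alp\"oge on 7 December 2026, but according to \cite[Section 1.4]{Tu} the accompanying archive omits the proofs, so we keep it as a hypothesis.

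Cooke \cite{Co} and Zygmund \cite{Zy} proved that $\|f\|_4\ll\|f\|_2$ for all Laplace eigenfunctions $f$ on $\R^2/\Z^2$. In dimension two, Bourgain's discrete restriction conjecture \cite{B} asserts that $4$ can be replaced by any finite exponent. The sixth moment was studied by Bombieri and Bourgain \cite{BB}, who obtained the bound $O(N^{7/2})$ for the threefold energy of the $N$ lattice points on a circle, and better conditional bounds for random circles by means of elliptic curves. Cushman, Demeter and Wu \cite{CDW} recently reached $O(N^{3+\eps})$. The best uniform estimate we have found in the literature is due to Xie and Zhang \cite{XZ}. It covers $p<6$ and is of weak type at $p=6$. In Sections \ref{sec:energy} and \ref{sec:tori} we obtain the whole conjectured range (the notation is explained in Section \ref{sec:definitions}).

\begin{theorem}\label{t:main}
Assume Conjecture \ref{conj:V}. Let $M$ be a flat two--dimensional torus and let $2\le p<\infty$. Then every Laplace eigenfunction $f$ on $M$ satisfies
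\begin{equation}\label{f:main}
	\|f\|_p \le C(p,M)\,\|f\|_2 \,.
\end{equation}
In particular, for any $k\ge 2$ and any finite set $A\subset\Q^2$ lying on a circle one has
\begin{equation}\label{f:main_energy}
	\T_k(A)\ll_k |A|^k \qquad\mbox{and}\qquad |kA|\gg_k |A|^k \,.
\end{equation}
\end{theorem}

Some arithmetic must enter here. The sets $U$ of unit vectors behind the counterexample to the unit distance conjecture, see \cite{ABG}, lie in number fields of growing degree and have $|kU|\le |U|^{O(\log k)}$.

In Section \ref{sec:arcs} we turn to the spacing of lattice points. Cilleruelo and C\'ordoba \cite{CC} showed that an arc of length $R^{1/2-\eps}$ on a circle of radius $R$ about the origin contains $O_\eps(1)$ lattice points. As far as we know, no exponent greater than $1/2$ has been reached. We prove the following statement, which is \cite[Conjecture 14]{CG}.

\begin{theorem}\label{t:arcs}
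Assume Conjecture \ref{conj:V} and let $\eps>0$. Then any arc of length $R^{1-\eps}$ on the circle $x^2+y^2=R^2$ contains $O_\eps(1)$ points of $\Z^2$.
\end{theorem}

There is a parallel problem for divisors. Erd\H{o}s and Rosenfeld \cite{ER} asked whether, for $n$ large in terms of $c$, the number of divisors of $n$ in $[\sqrt n,\sqrt n+cn^{1/4}]$ is bounded by an absolute constant. Chan \cite{Chan} settled the case of perfect squares. A conjecture of Ruzsa, recorded in \cite{ER}, predicts $O_\eps(1)$ divisors within $n^{1/2-\eps}$ of $\sqrt n$. Both statements are contained in the next result.

\begin{theorem}\label{t:divisors}
Assume Conjecture \ref{conj:V} and let $\eps>0$. Then for any positive integer $n$ and any $X>0$ the interval $[X,X+Xn^{-\eps}]$ contains $O_\eps(1)$ divisors of $n$.
\end{theorem}

Let us describe the proof of Theorem \ref{t:main}. If the $2k$th moment is much larger than the $(2k-2)$th, then a typical sum $z=\la_1+\dots+\la_k$ has many representations. As in \cite{CHM}, \cite{CG}, \cite{ShS}, we take a large fixed number of them at once. When a prime divides $\la_1$ to a lower power than the other summands, $\la_1/z$ is congruent to $1$ modulo this prime. Hence the first summands of our representations satisfy many simultaneous congruences. We show that for an extremal eigenfunction there are more of them than Vojta's inequality permits. Splitting frequencies by $p$--adic valuations in order to prove $\Lambda(p)$ estimates goes back to Chang \cite{Chang} and Bourgain and Chang \cite{BC}.

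\section{Definitions}
\label{sec:definitions}

We put $[t]=\{1,\dots,t\}$, $y_+=\max\{y,0\}$ and $e(y)=e^{2\pi iy}$. The notations $a\ll b$, $b\gg a$ and $a=O(b)$ have the same meaning, and subscripts list the parameters on which the constant may depend. Tori carry their Haar probability measure. For a finite subset $A$ of an abelian group, $kA$ is the $k$--fold sumset and
\[
	\T_k(A)=|\{(a_1,\dots,a_{2k})\in A^{2k} ~:~ a_1+\dots+a_k=a_{k+1}+\dots+a_{2k}\}| \,.
\]

The letter $K$ stands for $\Q$ or an imaginary quadratic field, and $\OK$ for its ring of integers. For a finite place $v$ with residue field of size $Nv$ let $|y|_v=Nv^{-\ord_v y}$, and let $|y|_\infty=|y|^{[K:\Q]}$. Then the product formula holds. The {\it height} of $y\in K^*$ is $h(y)=\sum_v(\log|y|_v)_+$, and heights on varieties are normalized in the same way.

Let $x=(x_1,\dots,x_t)$ be a tuple of distinct elements of $K^*$, $t\ge 2$. For a place $v$ define
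\[
	\kappa_v(i,j)=\big(-\log|x_i/x_j-1|_v\big)_+\,, \qquad
	D_v(x)=\max_{i,j}\, \log|x_i/x_j|_v \,,
\]
and
\begin{equation}\label{def:G}
	G_v(x)=\max_F \Big( \sum_{(i,j)\in F}\kappa_v(i,j)-\max_{(i,j)\in F}\kappa_v(i,j) \Big) \,,
\end{equation}
where $F$ runs over the forests on $[t]$ with at least one edge, the edges being oriented arbitrarily. The bracket in \eqref{def:G} is non--negative and is non--decreasing in each $\kappa_v(i,j)$. Finally, $D(x)=\sum_v D_v(x)$ and $G(x)=\sum_v G_v(x)$. Informally, $G$ counts the independent congruences among the $x_j$, with one congruence at each place discarded.

\section{Preliminaries}
\label{sec:preliminaries}

Our hypothesis is Vojta's Main Conjecture \cite[Conjecture 3.4.3]{Vo} with empty divisor. For varieties of general type it gives the Bombieri--Lang conjecture. We need it only for rational varieties, and for $\R^2/\Z^2$ only over $\Q(i)$.

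\begin{conjecture}\label{conj:V}
Let $X$ be a smooth projective variety over $K$, let $\mathcal{K}_X$ be a canonical divisor and $\mathcal{A}$ an ample divisor. For every $\eps>0$ there is a proper Zariski closed set $Z\subset X$ such that
\[
	h_{\mathcal{K}_X}(P)\le \eps\, h_{\mathcal{A}}(P)+O(1) \qquad\mbox{for all } P\in X(K)\setminus Z \,.
\]
\end{conjecture}

To avoid the exceptional set we use the Schwartz--Zippel lemma in the following form. The usual induction on the number of variables proves it.

\begin{lemma}\label{l:SZ}
Let $\Phi\in K[X_1,\dots,X_t]$ be non--zero, and let $x_1,\dots,x_t$ be independent random elements of $K$, none of which takes any value with probability greater than $\theta$. Then $\Pr(\Phi(x_1,\dots,x_t)=0)\le\theta\deg\Phi$.
\end{lemma}

Conjecture \ref{conj:V} enters only through the next lemma. The idea of applying it to blow--ups in order to control simultaneous congruences is taken from Silverman \cite{Si}.

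\begin{lemma}\label{l:clusters}
Assume Conjecture \ref{conj:V}. For any $t\ge2$ and $\eps>0$ there are a constant $C>0$ and a non--zero polynomial $\Phi\in K[X_1,\dots,X_t]$, divisible by all $X_i$ and all $X_i-X_j$ with $i\ne j$, such that
\begin{equation}\label{f:clusters}
	G(x)\le(1+\eps)D(x)+C
\end{equation}
for every $x\in K^t$ with $\Phi(x)\neq0$.
\end{lemma}

\begin{proof}
We regard $x$ as a point of $\mathbf{P}^{t-1}$. By a model we mean a smooth projective variety over $K$ with a birational morphism to $\mathbf{P}^{t-1}$. For a prime divisor $E$ on a model define the integers $\kappa_E(i,j)$, $D_E$, $G_E$ by the formulas of Section \ref{sec:definitions}, with $-\log|\cdot|_v$ replaced by $\ord_E$.

We first find a model $X$ on which $G_v-D_v$ is a Weil function for the divisor
\[
	\Delta=\sum_E (G_E-D_E)E \,.
\]
We use the standard properties of Weil functions, see \cite[Chapter 10]{La}. The expression $G_v-D_v$ is built by sums, differences and minima from terms $-\log|\varphi|_v$, where $\varphi$ is a non--zero rational function. We claim that on all sufficiently high models any such expression is a Weil function for the divisor whose coefficients are given by the same expression in the $\ord_E\varphi$. This is clear for a single term, and it is preserved by sums and differences. Suppose that it holds for two expressions, with divisors $\Delta_1$ and $\Delta_2$. By Hironaka's theorem we may pass to a model on which the fractional ideal $\mathcal{O}(-\Delta_1)+\mathcal{O}(-\Delta_2)$ is invertible, equal to $\mathcal{O}(-\Delta_0)$, say. Then $\Delta_1-\Delta_0$ and $\Delta_2-\Delta_0$ are effective with disjoint supports, and they remain so on higher models. Therefore $\Delta_0$ is the coefficientwise minimum of $\Delta_1,\Delta_2$, and the minimum of the two Weil functions is a Weil function for $\Delta_0$. This proves the claim. Summing over $v$, we get
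\begin{equation}\label{f:height_Delta}
	G(x)-D(x)=h_\Delta(x)+O(1)
\end{equation}
for the rational points of a dense open subset of $X$, which we identify with its image in $\mathbf{P}^{t-1}$.

Now consider the non--zero rational form
\[
	\omega=\dlog(x_2/x_1)\wedge\dots\wedge\dlog(x_t/x_1)\,, \qquad \dlog\varphi=d\varphi/\varphi \,.
\]
Let us show that $\operatorname{div}\omega\ge\Delta$. Fix $E$ and a forest $F$ at which the maximum $G_E$ is attained, and extend $F$ to a spanning tree $F'$. Then $\omega=\pm\bigwedge_{(i,j)\in F'}\dlog(x_i/x_j)$. If $\varphi=x_i/x_j$ has $\kappa_E(i,j)>0$, then we write
\[
	\dlog\varphi=\frac{\varphi-1}{\varphi}\,\dlog(\varphi-1) \,,
\]
where the first factor has order $\kappa_E(i,j)$ along $E$. A wedge product of logarithmic differentials has at most a simple pole along $E$. Indeed, each function is a unit times a power of a uniformizer $\varpi$, and $\dlog\varpi$ cannot occur twice. Hence
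\begin{equation}\label{f:ord_omega}
	\ord_E\omega\ge\sum_{(i,j)\in F}\kappa_E(i,j)-1 \,.
\end{equation}
If some edge of $F$ has $\kappa_E(i,j)\ge1$, then \eqref{f:ord_omega} gives $\ord_E\omega\ge G_E\ge G_E-D_E$. Otherwise $G_E=0$. In this case either $D_E\ge1$ and $\ord_E\omega\ge-1\ge-D_E$, or $D_E=0$, all $x_i/x_j$ are units at $E$, and $\ord_E\omega\ge0$. Thus $\operatorname{div}\omega-\Delta$ is effective, and outside its support we have $h_\Delta\le h_{\mathcal{K}_X}+O(1)$.

Fix an ample divisor $\mathcal{A}$ on $X$. The pull--back of a hyperplane is big, so for some $C_1>0$ we have on a dense open set
\[
	h_{\mathcal{A}}(x)\le C_1\sum_v\max_i\,\log|x_i/x_1|_v+O(1)\le C_1D(x)+O(1) \,.
\]
Combining \eqref{f:height_Delta} with Conjecture \ref{conj:V}, applied with $\eps/C_1$, we obtain \eqref{f:clusters} outside a proper closed subset of $\mathbf{P}^{t-1}$. It remains to take for $\Phi$ a suitable non--zero form vanishing on this subset.
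\end{proof}

\section{Higher energies of lattice points on circles}
\label{sec:energy}

In this section $K$ is imaginary quadratic, $m$ is a positive integer, and the set
\[
	\La=\{\la\in\OK ~:~ \la\bar\la=m\}
\]
is non--empty. We view the elements of $\OK$ as characters $\chi_\la$ of the dual torus, and for a function $a$ on $\La$ we put $f_a=\sum_\la a(\la)\chi_\la$. Call $a$ {\it admissible} if it is non--negative and $a(-\la)=a(\la)$. Then $f_a$ is real. Let
\[
	I_k(m)=\max\Big\{ \int f_a^{2k} ~:~ a \mbox{ is admissible},\ \sum_\la a(\la)^2=1 \Big\} \,.
\]
Thus $I_1(m)=1$. Our aim is to prove that $I_k(m)\ll I_{k-1}(m)$ uniformly in $m$.

Fix $k\ge2$ and $m$, and write
\[
	q=2k\,,\qquad I=I_k(m)\,,\qquad \delta=I_{k-1}(m)/I_k(m) \,.
\]
Until the end of the section all constants depend only on $k$ and $K$. Fix a function $a$ at which the maximum $I$ is attained, and let $\mu$ be the probability measure $\mu(\la)=a(\la)^2$. Choose a random solution of
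\[
	\la_1+\dots+\la_q=0\,,\qquad \la_i\in\La \,,
\]
giving each solution the probability $a(\la_1)\cdots a(\la_q)/I$. This distribution is invariant under permutations and under a simultaneous change of sign. A set $U\subseteq\La$ is {\it symmetric} if $U=-U$.

We need three auxiliary results, all of them unconditional. The first records what extremality says about our random solution. Part (b) is the familiar passage from a hypercontractive inequality to a spectral gap.

\begin{lemma}\label{l:extremal}
Let $U\subseteq\La$ be symmetric and $\eta=\mu(U)$. Then
\begin{itemize}
\item[\rm (a)] each $\la_i$ has distribution $\mu$;
\item[\rm (b)] $\Pr(\la_1,\la_2\in U)\le\eta^2+\eta(1-\eta)/(q-1)$;
\item[\rm (c)] $\Pr(\la_1,\la_2,\la_3\in U)\le\eta^{3/2}$;
\item[\rm (d)] $\Pr(\la_1=\la,\ \la_2=-\la)\le\delta\mu(\la)$ for every $\la\in\La$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g$ be an even real function on $\La$. For small real $\tau$ the function $a(1+\tau g)$ is admissible, so
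\begin{equation}\label{f:variation}
	\Ex\prod_{i=1}^q\big(1+\tau g(\la_i)\big)\le\Big(\sum_\la\mu(\la)\big(1+\tau g(\la)\big)^2\Big)^k \,,
\end{equation}
with equality at $\tau=0$. Comparing the linear terms gives $\Ex g(\la_1)=\sum_\la\mu(\la)g(\la)$. Both $\mu$ and the distribution of $\la_1$ are even, and (a) follows. For $g=1_U-\eta$ the linear terms of \eqref{f:variation} vanish, and the quadratic terms give
\[
	\binom q2\,\Ex\, g(\la_1)g(\la_2)\le k\eta(1-\eta) \,,
\]
which is (b). The function $a1_U$ is admissible, so $\|f_{a1_U}\|_q\le\eta^{1/2}I^{1/q}$. By the H\"older inequality
\[
	I\cdot\Pr(\la_1,\la_2,\la_3\in U)=\int f_{a1_U}^3f_a^{q-3}\le\eta^{3/2}I \,.
\]
Finally, the probability in (d) equals $\mu(\la)I^{-1}\int f_a^{q-2}$, which is at most $\delta\mu(\la)$.
\end{proof}

Next we bound from below the probability that $\la_1$ is the only one of the first $k$ summands which lies in $U$. For small $U$ it is crucial that this probability exceeds $\mu(U)/2$.

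\begin{lemma}\label{l:single}
Let $U\subseteq\La$ be symmetric with $\eta=\mu(U)\le1/2$, and put
\[
	\gamma=\Pr(\la_1\in U,\ \la_2,\dots,\la_k\notin U) \,.
\]
Then $\gamma\ge\eta/(k4^k)$. If $\eta\le1/(8k^2)$, then also $2\gamma-\eta\ge\eta/(4k)$.
\end{lemma}

\begin{proof}
Let $s=|\{i\in[q]:\la_i\in U\}|$. By parts (a) and (b) of Lemma \ref{l:extremal},
\[
	\Ex s=q\eta\,,\qquad \Ex s^2\le q\eta\big(2+(q-2)\eta\big)\le(k+1)q\eta \,.
\]
Hence $\Ex\, s(k+2-s)\ge q\eta$. The quantity $s(k+2-s)$ is at most $k^2$, and it is positive only for $1\le s\le k+1$. Therefore $\Pr(1\le s\le k+1)\ge\eta/k$. Given such a value of $s$, the set $\{i:\la_i\in U\}$ is uniformly distributed among the $s$--element subsets of $[q]$. At least one of these subsets meets $[k]$ exactly in $\{1\}$, and there are at most $4^k$ of them. This gives the first bound.

Using (b) again, we have $\eta-\gamma\le(k-1)\big(\eta^2+\eta/(2k-1)\big)$. Thus for $\eta\le 1/(8k^2)$
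\[
	2\gamma-\eta=\eta-2(\eta-\gamma)\ge\eta\Big(\frac1{2k-1}-2k\eta\Big)\ge\frac{\eta}{4k} \,,
\]
as claimed.
\end{proof}

Now we introduce the sets to which Lemma \ref{l:single} will be applied. For each finite place $v$ choose an integer median $n_v$, that is,
\begin{equation}\label{f:median}
	\mu(\{\la:\ord_v\la<n_v\})\le1/2\,,\qquad \mu(\{\la:\ord_v\la>n_v\})\le1/2 \,.
\end{equation}
Put $n_v^+=n_v$ and $n_v^-=\ord_vm-n_v$, and for $y\in K$ put $y^+=y$ and $y^-=\bar y$. For a pair $w=(v,\sigma)$ with $\sigma\in\{+,-\}$ and for $y\in\OK$ define
\[
	\a_w(y)=(n_v^\sigma-\ord_vy^\sigma)_+\,,\qquad \ell_w=\log Nv \,,
\]
where $\a_w(0)=0$. If $v\nmid m$, then $n_v^\pm=0$ and $\a_w$ vanishes identically, so all sums over $w$ below are finite. We have
\begin{equation}\label{f:ultra}
	\a_w(y+y')\le\max\{\a_w(y),\a_w(y')\}\,,\quad\mbox{with equality if } \a_w(y)\ne\a_w(y') \,.
\end{equation}
For $\la\in\La$ the relation $\bar\la=m/\la$ gives
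\begin{equation}\label{f:two_sides}
	\a_{(v,+)}(\la)=(n_v-\ord_v\la)_+\,,\qquad \a_{(v,-)}(\la)=(\ord_v\la-n_v)_+ \,.
\end{equation}
Put
\[
	\rho(\la)=\sum_w\ell_w\a_w(\la)=\sum_{v\ne\infty}|\ord_v\la-n_v|\log Nv\,,\qquad H=\Ex\rho(\la_1) \,.
\]
If $\la,\la'\in\La$, then $|\la/\la'|_\infty=1$, and the product formula shows that $2h(\la/\la')=\sum_{v\ne\infty}|\ord_v(\la/\la')|\log Nv$. Hence
\begin{equation}\label{f:rho_h}
	|\rho(\la)-\rho(\la')|\le2h(\la/\la')\le\rho(\la)+\rho(\la') \,.
\end{equation}

The last lemma says that $H$ cannot be carried by rare points of huge height.

\begin{lemma}\label{l:second_moment}
If $\delta$ is sufficiently small, then $\Ex\rho(\la_1)^2\ll(H+1)^2$.
\end{lemma}

\begin{proof}
Consider a solution with $\la_1+\la_2\ne0$. Let $u_i=\la_i/\la_3$ and
\[
	y=u_1+u_2=-(u_3+\dots+u_q)\ne0 \,.
\]
Since $\bar u_i=1/u_i$, we have $u_1u_2=y/\bar y$, so $u_1$ is a root of $T^2-yT+y/\bar y$. Thus $|u_1|_v\le\max\{1,|y|_v,|y/\bar y|_v\}$ at the finite places, while $|u_1|_\infty=1$. It follows that
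\[
	h(u_1)\le3h(y)\le3\sum_{i\ge3}h(u_i)+O(1) \,,
\]
and by \eqref{f:rho_h} we get $\rho(\la_1)\ll1+\max_{i\ge3}\rho(\la_i)$. Of course, any index $j\ne1$ can play the role of $2$ here.

Put $\xi=1+\rho(\la_1)$ and let $\zeta$ be the third largest of the numbers $1+\rho(\la_i)$, $i\in[q]$. We have shown that $\xi\ll\zeta$ unless $\la_1+\la_j=0$ for some $j$. By parts (a) and (d) of Lemma \ref{l:extremal},
\[
	\Ex\xi^2\ll\Ex\zeta^2+\delta\,\Ex\xi^2 \,,
\]
so $\Ex\xi^2\ll\Ex\zeta^2$ for small $\delta$. The level sets of $\rho$ are symmetric. Hence part (c) and Markov's inequality give, for $\tau>0$,
\[
	\Pr(\zeta>\tau)\le\binom q3\Pr(\xi>\tau)^{3/2}\ll\Pr(\xi>\tau)\,(\Ex\xi/\tau)^{1/2} \,.
\]
Integrating against $2\tau\,d\tau$ and using the Cauchy--Schwarz inequality, we obtain
\[
	\Ex\xi^2\ll\Ex\zeta^2\ll(\Ex\xi)^{1/2}\,\Ex\xi^{3/2}\le\Ex\xi\cdot(\Ex\xi^2)^{1/2} \,.
\]
Since $\Ex\xi=H+1$, the lemma follows.
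\end{proof}

We can now bound the ratio of two consecutive moments.

\begin{theorem}\label{t:ratio}
Assume Conjecture \ref{conj:V}. For every $k\ge2$ one has $I_k(m)\ll_{k,K}I_{k-1}(m)$, and hence $I_k(m)\ll_{k,K}1$.
\end{theorem}

\begin{proof}
We have to show that $\delta\gg1$, so we may suppose that $\delta$ is smaller than any convenient constant. Put
\[
	t=10k^34^k\,,\qquad \eps=1/(4t) \,,
\]
and let $\Phi$ and $C$ be given by Lemma \ref{l:clusters}. They do not depend on $m$.

{\it Many representations of one sum.} Let $z=\la_1+\dots+\la_k$. Conditionally on $z$, the tuples $(\la_1,\dots,\la_k)$ and $(-\la_{k+1},\dots,-\la_q)$ are independent and have the same distribution $\nu_z$. Namely, $\nu_z$ is supported on the $k$--tuples with sum $z$ and is proportional to the product of the values of $a$. Given $z$, take $t$ independent samples
\[
	(\la_{j,1},\dots,\la_{j,k})\,,\qquad j\in[t] \,,
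\]
from $\nu_z$. Put $x_j=\la_{j,1}$ and $x=(x_1,\dots,x_t)$. Unconditionally, each sample is distributed as $(\la_1,\dots,\la_k)$, and $(x_1,x_2)$ is distributed as $(\la_1,-\la_{k+1})$. By the Cauchy--Schwarz inequality and Lemma \ref{l:extremal}(d),
\begin{equation}\label{f:collision}
	\sum_\la\mu(\la)^2\le\Ex\sum_\la\Pr(x_1=\la\mid z)^2=\Pr(x_1=x_2)\le\delta \,.
\end{equation}
Applying Lemma \ref{l:SZ} for each fixed $z$, we deduce that
\begin{equation}\label{f:exceptional}
	\Pr(\Phi(x)=0)\le\deg\Phi\cdot\Ex\max_\la\Pr(x_1=\la\mid z)\ll\delta^{1/2} \,.
\end{equation}

{\it Forced congruences.} For $w=(v,\sigma)$ and $j\in[t]$ put
\[
	g_{w,j}=\Big(\a_w(x_j)-\max_{2\le i\le k}\a_w(\la_{j,i})\Big)_+ \,.
\]
Suppose that $g_{w,j}>0$. Then \eqref{f:ultra} gives
\begin{equation}\label{f:g_z}
	g_{w,j}\le\a_w(x_j)=\a_w(z) \,.
\end{equation}
Moreover, $z\ne0$ and $\ord_vz^\sigma=\ord_vx_j^\sigma=n_v^\sigma-\a_w(x_j)$, whereas
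\[
	\ord_v(z^\sigma-x_j^\sigma)\ge n_v^\sigma-\max_{2\le i\le k}\a_w(\la_{j,i}) \,.
\]
Hence $\ord_v(x_j^\sigma/z^\sigma-1)\ge g_{w,j}$. The ratio $x_i^\sigma/x_j^\sigma$ is either $x_i/x_j$ or its inverse. So, if the coordinates of $x$ are distinct, then
\begin{equation}\label{f:kappa_lower}
	\kappa_v(i,j)\ge\ell_w\min\{g_{w,i},g_{w,j}\} \qquad\mbox{for all } i\ne j \,.
\end{equation}

Fix a finite place $v$. By \eqref{f:two_sides} the two sets $\{j:g_{(v,\sigma),j}>0\}$, $\sigma=\pm$, are disjoint. On each of them take the star whose centre has the largest value of $g_{(v,\sigma),j}$, and use the union of these stars as the forest in \eqref{def:G}. By \eqref{f:kappa_lower}, the monotonicity of the bracket in \eqref{def:G}, and \eqref{f:g_z},
\[
	G_v(x)\ge\sum_{w=(v,\pm)}\ell_w\Big(\sum_jg_{w,j}-2\max_jg_{w,j}\Big)
	\ge\sum_{w=(v,\pm)}\ell_w\Big(\sum_jg_{w,j}-2\a_w(z)\Big) \,.
\]
(If the stars have no edges, then the middle expression is non--positive.) Also, \eqref{f:two_sides} gives
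\[
	D_v(x)\le\sum_{w=(v,\pm)}\ell_w\max_j\a_w(x_j) \,.
\]
At the infinite place $G_\infty(x)\ge0$ and $D_\infty(x)=0$. Consequently $D(x)\le\sum_j\rho(x_j)$, and the random variable
\[
	W=\sum_w\ell_w\Big(\sum_jg_{w,j}-2\a_w(z)-\max_j\a_w(x_j)\Big)
\]
satisfies $W\le G(x)-D(x)$ whenever the $x_j$ are distinct.

{\it Upper bound for $\Ex W$.} If $\Phi(x)\ne0$, then Lemma \ref{l:clusters} gives $W\le\eps\sum_j\rho(x_j)+C$. In any case $W\le\sum_j\rho(x_j)$, because $g_{w,j}\le\a_w(x_j)$. By the Cauchy--Schwarz inequality, Lemma \ref{l:second_moment} and \eqref{f:exceptional},
\begin{equation}\label{f:W_upper}
	\Ex W\le H/4+C+O\big(\delta^{1/4}(H+1)\big) \,.
\end{equation}

{\it Lower bound for $\Ex W$.} For each $w$ and each integer $b\ge1$ consider the symmetric set
\[
	U=U_{w,b}=\{\la\in\La ~:~ \a_w(\la)\ge b\} \,.
\]
By \eqref{f:median} and \eqref{f:two_sides} we have $\eta=\eta_{w,b}:=\mu(U)\le1/2$. Let $\gamma=\gamma_{w,b}$ be as in Lemma \ref{l:single}, and let $\theta=\theta_{w,b}$ be the probability that $x_j\in U$ for at least one $j$. The number $g_{w,j}$ counts the levels $b$ for which $x_j\in U$ and $\la_{j,2},\dots,\la_{j,k}\notin U$. Further, $\Pr(\a_w(z)\ge b)\le k\eta$ by \eqref{f:ultra}. Therefore
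\begin{equation}\label{f:levels}
	H=\sum_{w,b}\ell_w\,\eta_{w,b}\,,\qquad
	\Ex W\ge\sum_{w,b}\ell_w\,(t\gamma_{w,b}-2k\eta_{w,b}-\theta_{w,b}) \,.
\end{equation}
We claim that $t\gamma-2k\eta-\theta\ge\eta$ for all $w$ and $b$.

If $\eta>1/(8k^2)$, then $\theta\le1<8k^2\eta$, and the first bound of Lemma \ref{l:single} gives
\[
	t\gamma-2k\eta-\theta\ge(10k^2-2k-8k^2)\eta\ge\eta \,.
\]
Now let $\eta\le1/(8k^2)$. If $x_j\in U$, then by \eqref{f:ultra} either $\a_w(z)\ge b$, or another summand of the $j$th sample lies in $U$. The first event is the same for all $j$, so
\[
	\theta\le k\eta+t(\eta-\gamma) \,.
\]
By the second bound of Lemma \ref{l:single},
\[
	t\gamma-2k\eta-\theta\ge t(2\gamma-\eta)-3k\eta\ge\Big(\frac t{4k}-3k\Big)\eta\ge\eta \,.
\]
This proves the claim, and \eqref{f:levels} yields $\Ex W\ge H$.

{\it Conclusion.} Comparing the last inequality with \eqref{f:W_upper}, we see that for small $\delta$ one has $H\le H_0:=2C+1$. Then the set $B=\{\la\in\La:\rho(\la)\le2H_0\}$ has $\mu(B)\ge1/2$. By \eqref{f:rho_h}, the ratio of any two elements of $B$ has height at most $2H_0$, so $|B|\ll1$ by Northcott's theorem. Finally, \eqref{f:collision} gives
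\[
	\delta\ge\sum_{\la\in B}\mu(\la)^2\ge\frac1{4|B|}\gg1 \,,
\]
which is what we wanted.
\end{proof}

\section{Eigenfunctions on flat tori}
\label{sec:tori}

Here we deduce Theorem \ref{t:main}. Let $a$ be any complex function on the set $\La$ of the previous section. The function $a^*(\la)=(|a(\la)|^2+|a(-\la)|^2)^{1/2}$ is admissible and majorizes $|a|$. Expanding the $2k$th moment and using Theorem \ref{t:ratio}, we get
\begin{equation}\label{f:weighted}
	\|f_a\|_{2k}^{2k}\le\|f_{a^*}\|_{2k}^{2k}\le2^kI_k(m)\Big(\sum_\la|a(\la)|^2\Big)^k\ll_{k,K}\|f_a\|_2^{2k} \,.
\end{equation}

It suffices to prove \eqref{f:main} for $p=2k$ and a non--zero eigenvalue. Identify the dual lattice of $M$ with $\Z^2$. The frequencies of an eigenfunction are then the integer points on an ellipse $Q=c$, where $Q$ is a positive definite quadratic form depending only on $M$.

Suppose first that $Q$ is proportional to an integral form. After scaling we have $Q=c_1X^2+c_2XY+c_3Y^2$ with $c_i\in\Z$. Put $d=c_2^2-4c_1c_3<0$ and $K=\Q(\sqrt d)$. The map
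\[
	(X,Y)\mapsto\la=c_1X+\frac{c_2+\sqrt d}2\,Y
\]
is an injective homomorphism from $\Z^2$ to $\OK$, and $\la\bar\la=c_1Q(X,Y)$. The $2k$th moment depends only on the coefficients and on the additive relations among the frequencies. Hence \eqref{f:main} follows from \eqref{f:weighted}.

In the remaining case write $Q=\sum_i\beta_iQ_i$, where the $Q_i$ are non--zero rational forms and the real numbers $\beta_i$ are linearly independent over $\Q$. Then $Q_1$ is constant on the integer points of the ellipse, and it is not proportional to $Q$. By B\'ezout's theorem there are at most four frequencies, so $\|f\|_\infty\le2\|f\|_2$.

It remains to prove \eqref{f:main_energy}, and we may assume that $|A|\ge3$. Then the centre of the circle is rational. After a translation and a dilation, $A$ becomes a set of Gaussian integers of equal norm. Taking $a=1_A$ in \eqref{f:weighted}, we obtain $\T_k(A)\ll_k|A|^k$. The second estimate follows from the Cauchy--Schwarz inequality $|A|^{2k}\le|kA|\,\T_k(A)$. $\hfill\Box$

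\section{Short arcs and close divisors}
\label{sec:arcs}

In the proof of Theorem \ref{t:ratio} all congruences came from finite places. If we use the infinite place instead, then Lemma \ref{l:clusters} bounds the number of divisors which are close to each other.

\begin{theorem}\label{t:close}
Assume Conjecture \ref{conj:V}. Let $\eps>0$, let $n\in\OK$ be non--zero, and let $S\subset\OK$ be a set of divisors of $n$ such that
\[
	|y/y'-1|_\infty\le|n|_\infty^{-\eps} \qquad\mbox{for all } y,y'\in S \,.
\]
Then $|S|\ll_{K,\eps}1$.
\end{theorem}

\begin{proof}
Put $t=\lceil3/\eps\rceil+2$ and take $\Phi$ and $C$ from Lemma \ref{l:clusters}, applied with $1$ in place of $\eps$. Suppose that $x\in S^t$ and $\Phi(x)\ne0$. Any spanning tree on $[t]$ shows that
\[
	G(x)\ge G_\infty(x)\ge(t-2)\eps\log|n|_\infty\ge3\log|n|_\infty \,.
\]
At a finite place $D_v(x)\le\ord_vn\cdot\log Nv$, and $D_\infty(x)\le\log4$. Thus $D(x)\le\log|n|_\infty+\log4$, and \eqref{f:clusters} gives
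\[
	\log|n|_\infty\le C+2\log4 \,.
\]
Only finitely many $n\in\OK$ satisfy this inequality, and each of them has finitely many divisors. For all other $n$ the polynomial $\Phi$ vanishes on $S^t$. Lemma \ref{l:SZ}, applied to the uniform distribution on $S$, then gives $|S|\le\deg\Phi$.
\end{proof}

Theorem \ref{t:divisors} is the case $K=\Q$. For Theorem \ref{t:arcs} take $K=\Q(i)$ and $n=R^2$, which we may assume to be a positive integer. Every lattice point on the circle divides $n$ in $\Z[i]$. Two points $y,y'$ of an arc of length $R^{1-\eps}$ satisfy
\[
	|y/y'-1|_\infty\le R^{-2\eps}=|n|_\infty^{-\eps/2} \,,
\]
so Theorem \ref{t:close} applies.

\begin{remark}
{\rm Bourgain and Rudnick \cite{BR} conjectured a uniform $L^2$ bound for restrictions of toral eigenfunctions to real analytic hypersurfaces. For segments in $\R^2/\Z^2$ it is known to depend on arcs of length $R^{1/2}$, see \cite{BR}, \cite{HZ}, and so it follows from Conjecture \ref{conj:V}. Indeed, let $f(y)=\sum_{|\la|=R}a(\la)e(\la\cdot y)$ and let $u$ be a unit vector. An interval of length two contains $O(1)$ of the numbers $\la\cdot u$, counted with multiplicity, because the corresponding $\la$ lie on at most two arcs of length $O(R^{1/2})$ and Theorem \ref{t:arcs} applies. Majorizing $1_{[0,1]}$ by an integrable function whose Fourier transform is supported in $[-1,1]$, we obtain
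\[
	\int_0^1|f(y_0+su)|^2\,ds\ll\sum_{|(\la-\la')\cdot u|\le1}|a(\la)||a(\la')|\ll\|f\|_2^2 \,,
\]
uniformly in $R$, $y_0$ and $u$.}
\end{remark}

\bigskip

{\bf Question.} Does Theorem \ref{t:main} already follow from the Bombieri--Lang conjecture? Our proof needs heights, since it applies Conjecture \ref{conj:V} to varieties whose rational points are dense.

\end{document}
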